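\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{problem}{Problem}

\newcommand\A{\mathcal{A}}
\newcommand\B{\mathcal{B}}
\newcommand\C{\mathcal{C}}
\newcommand\F{\mathcal{F}}
\newcommand\Q{\mathcal{Q}}
\newcommand\R{\mathcal{R}}
\newcommand\T{\mathcal{T}}
\newcommand\EE{\mathbb{E}}
\newcommand\Id{\mathrm{Id}}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{A Behrend-type upper bound for monotone paths\\
and for anti-chains of linearly separable sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that an $x$-monotone path in an arrangement of $n$ lines has at most
$n^2/2^{(\log n)^c}$ edges, for an absolute constant $c>0$ and all large $n$.
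Balogh, Regev, Smyth, Steiger and Szegedy constructed paths with
$n^2/2^{O(\sqrt{\log n})}$ edges, so the bound is best possible apart from the
value of $c$. By a reduction of Pinchasi and Rote, a bound of the same form
holds for anti-chains of linearly separable subsets of $n$ points in the plane.
\end{abstract}

\section{Introduction}

Consider $n$ non-vertical lines in the plane. A \emph{monotone path} in their
arrangement is the graph of a continuous function $F\colon\mathbb R\to\mathbb R$
that is contained in the union of the lines. Its \emph{edges} are its maximal
straight pieces. Let $\lambda(n)$ denote the largest possible number of edges.
The levels of an arrangement, which are dual to $k$-sets, are special monotone
paths. They have $O(n^{4/3})$ edges by Dey (\cite{D98}), and a further power
saving for the middle level was announced in \cite{O26}. General monotone paths
can be far longer. Sharir (see \cite{EG89}), Matou\v sek (\cite{M91}), and
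Radoi\v ci\'c and T\'oth (\cite{RT03}) obtained the exponents $3/2$, $5/3$ and
$7/4$, and the record, due to Balogh et al.\ (\cite{BRSSS04}), is
\[
\lambda(n)\ge n^2\,2^{-O(\sqrt{\log n})}.
\]
The published upper bounds known to us are quadratic (see \cite{RT03,Z25}),
except for those of Dumitrescu (\cite{D05}) for arrangements with
$O(\log\log n)$ slopes.

A subset of a planar point set is \emph{linearly separable} if it can be cut off
by a half-plane. Morris and Efrat asked for the largest size $g(n)$ of an
anti-chain of such subsets, over all sets of $n$ points in general position.
Pinchasi and Rote (\cite{PR07}) proved that
$\lambda(n)/2\le g(n)\le 2\lambda(n)+4$. Both questions therefore come down to
the following one.

\begin{problem}\label{problem}
How fast does $n^2/\lambda(n)$ grow?
\end{problem}

In two natural relaxations there is little or no saving. Arrangements of
pseudolines admit monotone paths with $\Omega(n^2/\log n)$ edges (\cite{M91}),
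and anti-chains of convex pseudo-discs can have quadratic size (\cite{PR07}).
Balogh et al.\ left open whether straight lines behave differently. We show that
they do, and that the saving has the same shape as in their construction.

\begin{theorem}\label{thm:path}
There is an absolute constant $c>0$ such that
$\lambda(n)\le n^2\,2^{-(\log n)^c}$ for all sufficiently large $n$.
\end{theorem}

Together with \cite{BRSSS04} and \cite{PR07} this gives the corresponding answer
to the question of Morris and Efrat.

\begin{theorem}\label{thm:antichain}
There are absolute constants $c,C>0$ such that, for all sufficiently large $n$,
\[
n^2\,2^{-C\sqrt{\log n}}\le g(n)\le n^2\,2^{-(\log n)^c}.
\]
\end{theorem}

Our constant $c$ is very small, and we do not determine the best exponent.

The construction in \cite{BRSSS04} is recursive: each round places many small
copies of a path in a grid pattern. We show that every very long path contains
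such a hierarchy of grids, and then we bound the size of the hierarchy. In
Section~\ref{sec:triangles} we find many points near the path that are almost
covered by few lines in each of three directions. In Section~\ref{sec:grid} we
show that such a set looks either fully two-dimensional or like a single point
at almost every scale, and that it changes between these states only a few
times. Section~\ref{sec:tree} turns this into a tree of squares. In
Section~\ref{sec:steep} we show that a large grid forces the path to use steep,
nearly parallel lines, and that such lines are used inefficiently in every grid
higher up in the tree. Section~\ref{sec:proof} iterates this.

Lemma~\ref{lem:pairwise} is a crossing-sensitive form of the extreme-slope
argument in \cite{D05}. Proposition~\ref{prop:profile} is in the spirit of
Hochman's inverse theorem for entropy (\cite{H14}), but it counts the exceptional
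scales instead of bounding their proportion. Its proof uses Eldan's stochastic
localization (\cite{E13}), and starts from a computation like those in heat-flow
proofs of Brascamp--Lieb inequalities (\cite{CLL04}).

\paragraph{Conventions.}
We write $\log$ for the logarithm to base 2. We put $N=\log n$ and $L=N^\alpha$,
where $0<\alpha\le1/100$ is a constant to be chosen at the end. \emph{We assume
that $n$ is large and that $F$ is a monotone path with at least $n^22^{-L}$
edges}, and we derive a contradiction. Note that $\log N\le L$ and
$2^{O(L^2)}=n^{o(1)}$. The symbols $O(\cdot)$, $\lesssim$ and $\approx$ hide
positive constants that do not depend on $n$ or $\alpha$. The letters $C$ and
$\kappa$ denote sufficiently large and sufficiently small constants of this kind.
The \emph{magnitude} of $r>0$ is $\lfloor\log r\rfloor$, and $D(p,r)$ is the
closed disc of radius $r$ around $p$. We omit inessential rounding.

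\section{Small triangles along a long path}\label{sec:triangles}

Two lines \emph{cross over} an open interval $I$ if they meet in a point whose
$x$-coordinate lies in $I$.

\begin{lemma}\label{lem:pairwise}
Consider a subpath of $T$ consecutive edges, lying over the open interval $I$.
Suppose that among the lines of these edges $X$ pairs cross over $I$, but no
$k+1$ lines cross pairwise over $I$. Then $T\le C_k(X+1)^{1-2^{1-k}}$, where
$C_k$ depends only on $k$.
\end{lemma}

\begin{proof}
Let the \emph{rank} of one of these lines be the largest size of a pairwise
crossing family in which it has the largest slope. If $\ell_1,\ell_2,\ell_3$
have increasing slopes, then the $x$-coordinate of $\ell_1\cap\ell_3$ lies
between those of the other two crossings. Hence, of two lines that cross over
$I$, the one with the larger slope has the larger rank. We prove the bound, by
induction on $k$, for every subpath whose ranks lie among $k$ consecutive
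integers.

Let $\ell$ have the largest of these ranks. No edge of larger slope meets
$\ell$ within the subpath. So $F\ge\ell$ before any edge on $\ell$ and
$F\le\ell$ after it, and $\ell$ carries only one edge. The reverse inequalities
hold for a line $\ell'$ of the smallest rank. Thus $\ell\le\ell'$ near the left
end and $\ell'\le\ell$ near the right end, and the two lines cross if they are
distinct. For $k=1$ this gives $T=1$.

For $k\ge2$, one of the two extreme ranks has at most $\sqrt X$ lines. Deleting
their edges leaves $r\le\sqrt X+1$ subpaths, whose numbers $X_j$ of crossing
pairs sum to at most $X$. With $\beta=2^{2-k}$, induction and concavity give
$T\le\sqrt X+C_{k-1}r^\beta(X+r)^{1-\beta}\le C_k(X+1)^{1-\beta/2}$.
\end{proof}

The maps $(x,y)\mapsto(x,ay+bx)$ with $a\ne0$ preserve monotone paths. The
slopes of the lines may be of wildly different sizes, so it takes some work to
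find one such map that suits many parts of the path at once.

\begin{lemma}\label{lem:frame}
After a suitable map of this kind there are at least $n^22^{-O(L)}$ disjoint
bounded open intervals $I$ with the following property. Three lines, with slopes
in $[0,1/8]$, $[1,2]$ and $[16,\infty)$ respectively, cross pairwise over $I$,
and each of them carries an edge of $F$ lying over $I$.
\end{lemma}

\begin{proof}
Cut the bounded edges into subpaths of $T=2^{CL}$ edges. At least half of the
subpaths have $X=O(2^LT)$. By Lemma~\ref{lem:pairwise} each of these has
$2\cdot20^{18}$ pairwise crossing lines, if $C$ is large enough.

Given such a family, divide the range of its slopes into 20 equal parts. Keep
the most populated part, and put aside the slope farthest from it. Do this 18
times, and let $b_0$ be a slope in the last part. The distances from $b_0$ to the
slopes put aside decrease by factors of at least 9, and nine of these slopes lie
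on the same side of $b_0$. After a reflection, if necessary, we thus have
$n^22^{-O(L)}$ intervals, each with ten lines whose slopes satisfy
\[
b_0<b_1<\dots<b_9,\qquad b_{j+1}-b_0\ge4(b_j-b_0).
\]

A pair of lines belongs to at most one interval. Sort all $n$ lines by slope,
and discard the intervals in which two of the ten lines are fewer than
$n2^{-CL}$ places apart. For a new large $C$ we lose at most half of the
intervals. By choosing three of the $n$ slopes at random, we find $t_0,t_1,t_2$
such that a $2^{-O(L)}$ fraction of the intervals satisfy
$t_0\in[b_0,b_1]$, $t_1\in[b_3,b_4]$ and $t_2\in[b_6,b_7]$. Keep only these, and
shear so that $t_0=0$. Now $b_1\ge0$ and $b_{j+1}\ge4b_j$ for $j\ge1$. It
suffices to show that $b_5$ has the same magnitude for a $2^{-O(L)}$ fraction of
the intervals, since we can then rescale $y$ and use the slopes $b_1,b_5,b_9$.

Denote the lines with slopes $b_1,b_2,b_5,b_8,b_9$ by $\ell_1,\dots,\ell_5$. For
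$j=1,2$ let $\|\cdot\|_j$ be the Euclidean norm after dividing $y$ by $t_j$. In
both scalings $\ell_1,\ell_2$ have slopes in $[0,1/4]$, and $\ell_4,\ell_5$ have
slopes at least 4. The slope of $\ell_3$ is at least 4 in the first scaling and
at most $1/4$ in the second. Let $Z$ consist of the points $p=\ell_1\cap\ell_5$,
one for each interval $I_p$, and write $|Z|=n^2/K$, where $K=2^{O(L)}$. All five
lines of $p$ meet $\ell_1$ over $I_p$, and so they pass within distance $2|I_p|$
of $p$ in both norms.

\begin{claim}\label{cl:center}
Fix one of the norms, a point $o$, and $\delta\ge2^{-O(L)}$. After discarding at
most $\delta|Z|$ points of $Z$, the distances $\|p-o\|$ have only $2^{O(L)}$
magnitudes, and they satisfy $|I_p|\le\kappa\|p-o\|$.
\end{claim}

Indeed, $\|p-o\|$ is comparable to the larger of the distances from $o$ to
$\ell_1$ and $\ell_5$, so it has $O(n)$ magnitudes. For each magnitude only
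$O(1)$ points violate $|I_p|\le\kappa\|p-o\|$, because the intervals are
disjoint. Discard these $O(n)$ points. Every vector makes an angle of at least
$30^\circ$ either with both of $\ell_1,\ell_2$ or with both of $\ell_4,\ell_5$.
So two lines of each remaining point $p$ are at distance $\approx\|p-o\|$ from
$o$, and these two lines determine $p$. Hence the magnitude $i$ occurs for at
most $n_i^2$ points, where $n_i$ counts the lines at distance $\approx2^i$ from
$o$, and $\sum_i n_i=O(n)$. The magnitudes with $n_i\le\kappa\delta n/K$ account
for at most $\delta|Z|/2$ points, and there are $O(K/\delta)$ other magnitudes.
This proves the claim.

Now consider the ordered pairs $(p,q)$ of distinct points of $Z$ with the same
line $\ell_3$. By convexity there are at least $|Z|n/(2K)$ of them, and each
point is in at most $2n$. Choose $C_0$ so that, in either norm, any line of type
$\ell_1$ and any line of type $\ell_5$ that both meet a unit disc cross within
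distance $C_0$ of its center. Put $\eta=(8K)^{-2}$. Call $(p,q)$ \emph{short},
for a given norm, if fewer than $\eta|Z|$ points of $Z$ lie within distance
$2C_0\|p-q\|$ of $p$.

Suppose that $p$ has $s_p>0$ short partners $q$, the farthest at distance $r_p$.
Their lines $\ell_1$ are distinct, and so are their lines $\ell_5$. This gives
$s_p^2$ pairs of lines that cross within distance $C_0r_p$ of $p$. A given pair
of lines arises from fewer than $\eta|Z|$ points $p$, because all these points
lie within distance $2C_0r_p$ of the one with the largest $r_p$. Therefore
$\sum_ps_p^2\le\eta|Z|n^2$, and $\sum_ps_p\le\sqrt\eta\,|Z|n$. At least
$|Z|n/(4K)$ pairs are thus short in neither norm.

By a random choice there are $o_1,o_2\in Z$ such that an $\eta^2$ fraction of
these pairs satisfy $\|p-o_j\|_j\le2C_0\|p-q\|_j$ for $j=1,2$. For such a pair,
\[
\|p-q\|_j\approx\max\bigl(\|p-o_j\|_j,\|q-o_j\|_j\bigr).
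\]
Apply Claim~\ref{cl:center} to $o_1$ and $o_2$ with $\delta=\eta^2/(32K)$. We are
left with at least $2^{-O(L)}|Z|n$ pairs for which both distances $\|p-q\|_j$
have only $2^{O(L)}$ magnitudes and are much larger than $|I_p|+|I_q|$. Moving
$p$ and $q$ onto their common line $\ell_3$ changes these distances by bounded
factors. Hence $\|p-q\|_1/\|p-q\|_2\approx b_5/t_1$. So a single magnitude of
$b_5$ occurs for $2^{-O(L)}|Z|n$ pairs, and therefore for $2^{-O(L)}|Z|$ points.
\end{proof}

From now on the coordinates are those of Lemma~\ref{lem:frame}.

\begin{proposition}\label{prop:points}
There is a set $P$ of $M$ points, $n^22^{-O(L^2)}\le M\le n^2$, with disjoint
open intervals $I_p$ containing their $x$-coordinates, such that:
\begin{enumerate}
\item[(a)] each $p\in P$ is within distance $2|I_p|$ of a point $\hat p$ of the
path, and the points $\hat p$ are interior points of distinct edges;
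\item[(b)] there are three directions, with pairwise angles $\gtrsim1$, for each
of which $P$ has a partition into at most $n$ parts such that the line through
any two points of one part is within angle $O(1/N)$ of that direction;
\item[(c)] for each $p\in P$, the distances from $p$ to the other points of $P$
have at most $2^{O(L)}$ magnitudes.
\end{enumerate}
\end{proposition}

\begin{proof}
Keep an $N^{-O(1)}$ fraction of the intervals of Lemma~\ref{lem:frame}, so that
the three lines are within angle $1/N$ of three fixed directions. We speak of
three \emph{classes} of lines. The three lines of an interval bound a triangle,
possibly a single point, whose angles are $\gtrsim1$. Let $p$ be the midpoint of
its side on the flattest line, and let $w_p$ be its diameter. The set $P_0$ of
these midpoints satisfies (a). Since the intervals are disjoint,
$|p-o|\gtrsim w_p$ for all $o\in P_0\setminus\{p\}$. Consequently:
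\begin{enumerate}
\item[($*$)] All three lines of $p$ are at distance $O(|p-o|)$ from $o$. If
$w_p\le\kappa|p-o|$, two of them are at distance $\approx|p-o|$. Otherwise at
least one is, because the inradius of the triangle is $\approx w_p$.
\end{enumerate}
Write $\nu(p,r)=|P_0\cap D(p,r)|$.

\begin{claim}\label{cl:jump}
Let $R\ge1$ and $U\ge4$. Only $O(n^2U^{-1/3})$ points $p\in P_0$ have a radius
$r$ with $\nu(p,r)\le R$ and $\nu(p,2r)\ge RU$.
\end{claim}

To prove this, put each point of $P_0$ into a set $\C$ independently with
probability $1/(RU)$, and let $d(p)$ be the distance from $p$ to $\C$. Call $p$
\emph{caught} if $0<d(p)<\infty$ and $\nu(p,d(p)/2)\le R$. Each point counted in
the claim is caught with probability at least $1/3$. By Jensen's inequality it
suffices to show that, for every $\C$, the number of caught points is
\begin{equation}\label{eq:caught}
O\bigl(R|\C|+n^{4/3}(R|\C|)^{1/3}\bigr).
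\end{equation}
Note that a disc of radius $O(r)$ contains $O(R)$ caught points with
$d(p)\approx r$.

For a caught point $p$ put $S_p=\C\cap D(p,Cd(p))$. First count the points for
which $S_p$ has diameter greater than $d(p)/C$. By the well-separated pair
decomposition (\cite{CK95}), there is a list of $O(|\C|)$ pairs such that for any
two distinct $o,o'\in\C$ some listed pair $(e,e')$ has
$|o-e|,|o'-e'|\le|o-o'|/4$. So each of these points $p$ has a listed pair with
$|e-e'|\approx d(p)$ and $|p-e|=O(d(p))$. There are $O(R|\C|)$ such points.

For the other caught points, the distance from $S_p$ to the rest of $\C$ exceeds
the diameter of $S_p$. These sets $S_p$ are therefore nested or disjoint, and
there are at most $2|\C|$ of them. Fix one such set $S$ and a point $o\in S$, and
let $X_S$ points $p$ have $S_p=S$. They satisfy $|p-o|\approx d(p)$. Split them
at the median of $|p-o|$ into an inner and an outer half. In the next two
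paragraphs the implied constants do not depend on $C$.

Suppose that $X_i=O(R)$ outer points have $|p-o|$ of magnitude $i$. Only $O(1)$
of them have $w_p>\kappa|p-o|$, and two lines determine a point. So by ($*$)
they have $\gtrsim\sqrt{X_i}\gtrsim X_i/\sqrt R$ lines at distance $\approx2^i$
from $o$. Summing over $i$, we obtain $\gtrsim X_S/\sqrt R$ such lines in one
class. The inner half uses $\gtrsim\sqrt{X_S}$ lines of one of the other two
classes.

An outer line chosen for $p$ crosses each of these inner lines at a point $z$
with $|z-o|\approx d(p)$, again by ($*$). If $C$ is large, then $S$ is exactly
the set of points of $\C$ whose distance from $z$ is at most $2d(z)$. Different
sets $S$ therefore give different crossings, and
$\sum_SX_S^{3/2}\lesssim n^2\sqrt R$. H\"older's inequality now gives
\eqref{eq:caught}, and the claim follows.

Apply Claim~\ref{cl:jump} with $U=2^{CL}$ and with every power of two as $R$. We
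obtain a set $P_1$, containing half of $P_0$, such that
$\nu(p,2r)\le2U\nu(p,r)$ for all $p\in P_1$ and $r>0$. If $p,q\in P_1$ and
$r\le|p-q|<2r$, then $\nu(q,r/2)\ge(2U)^{-3}\nu(p,r/4)$, and hence
$\nu(p,4r)\ge(1+(2U)^{-3})\,\nu(p,r/4)$. This can happen for only $O(U^3N)$
magnitudes of $r$, which proves (c) for $P_1$.

Finally, $\nu(p,\kappa w_p)=1$, so that
$\nu(p,Nw_p)\le(2U)^{O(\log N)}=2^{O(L^2)}$ for $p\in P_1$. A digraph with
out-degrees at most $\Delta$ is $(2\Delta+1)$-colorable. Hence there is a set
$P\subseteq P_1$ of size at least $2^{-O(L^2)}|P_1|$ in which
$|p-q|>N\max(w_p,w_q)$ for all $p\ne q$. Partitioning $P$ according to the lines
of each class gives (b).
\end{proof}

\section{Three directions force a hierarchy of grids}\label{sec:grid}

For $p\in P$ and $u\in\mathbb R$ put
\[
f_p(u)=\log\frac{M}{|P\cap D(p,2^{-u})|}.
\]
Roughly speaking, this function has slope 2 at scales where $P$ looks like a
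grid, and slope 0 where it looks like a point.

\begin{proposition}\label{prop:profile}
For at least half of the points $p\in P$ there is a union $\A_p$ of $O(L^4)$
intervals such that
\[
f_p(u)=2\,\bigl|\A_p\cap(-\infty,u]\bigr|+O(L^2\sqrt N)\qquad\text{for all }u.
\]
\end{proposition}

\begin{proof}
An affine map of bounded distortion does not affect the statement, so we may
assume that the directions in (b) form angles of $60^\circ$. In this proof
entropies are taken to base $e$.

Let $p$ be uniform in $P$, let $B_t$ be an independent planar Brownian motion,
and observe $Y_t=tp+B_t$. Let $\F_t$ be the filtration generated by $Y$. The law
of $p$ given $\F_t$ is
$\mu_t(q)\propto\exp(\langle q,Y_t\rangle-t|q|^2/2)$. Denote its mean, covariance
matrix and third central moments by $m$, $\Sigma$ and $K_{ijk}$. We use the
standard equations of this process (see \cite{E13,LS01}): the process $W$ with
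$dW=dY-m\,dt$ is an $\F_t$-Brownian motion, and
\begin{equation}\label{eq:filter}
\begin{gathered}
d\mu(q)=\mu(q)\langle q-m,dW\rangle,\qquad dm=\Sigma\,dW,\\
d\Sigma_{ij}=\textstyle\sum_kK_{ijk}\,dW_k-(\Sigma^2)_{ij}\,dt.
\end{gathered}
\end{equation}
We also use Duncan's formula (\cite{D70}), valid for any finitely supported law
of $p$:
\begin{equation}\label{eq:duncan}
H(p)=\frac12\int_0^\infty\EE\tr\Sigma\,dt.
\end{equation}
Put $\tau=\ln t$ and $\Theta=t\Sigma$. Let $\theta\pm\gamma$ be the eigenvalues of
$\Theta$, where $0\le\gamma\le\theta$. Then $\EE\int\theta\,d\tau=\ln M$. We shall
see that $\Theta$ is usually close to $0$ or to the identity.

\medskip\noindent{\bf Step 1. The covariance is nearly isotropic.}
Take one of the three directions, with unit vector $e$ and unit normal $v$. Let
$\ell$ be the part containing $p$ in the corresponding partition, and let
$\Sigma^\ell$ be the covariance of $p$ given $\ell$ and $\F_t$. By (b), we have
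$\Sigma^\ell_{vv}\le\varepsilon^2\tr\Sigma^\ell$ with $\varepsilon=O(1/N)$, and
hence $|\Sigma^\ell_{ev}|\le\varepsilon\tr\Sigma^\ell$. Put
$\beta=\Sigma_{ev}/\tr\Sigma\in[-\frac12,\frac12]$. Conditioning on $\ell$ reduces
the variance in direction $e-\beta v$ on average, so
\[
(1-2\varepsilon)\,\EE[\tr\Sigma^\ell\mid\F_t]
\le\langle e-\beta v,\Sigma(e-\beta v)\rangle
\le\Sigma_{ee}-\frac{\Sigma_{ev}^2}{\tr\Sigma}.
\]
Summed over the three directions, $\Sigma_{ee}$ gives $\frac32\tr\Sigma$ and
$\Sigma_{ev}^2$ gives $\frac32(\gamma/t)^2$. Apply \eqref{eq:duncan}, also
conditionally on $\ell$, and use $H(p\mid\ell)\ge\ln M-\ln n$. The result is
\begin{equation}\label{eq:isotropy}
\frac38\,\EE\int\frac{\gamma^2}{\theta}\,d\tau
\le3\ln n-\frac32\ln M+O(1)=O(L^2).
\end{equation}

\noindent{\bf Step 2. The noise is small.}
For $q\in P$ let $\R_q$ be the set of powers of two $r$ such that
$r/2<|q-q'|\le r$ for some $q'\in P$. Put
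\[
A_t(q)=\max_{r\in\R_q}\ \sup_{s\le t}\bigl(r|Y_s-sq|-sr^2/16\bigr),
\qquad A=A_\infty(p).
\]
By (c) and Brownian scaling, $A$ is a maximum of $2^{O(L)}$ variables distributed
as $\sup_s(|B_s|-s/16)$. These have exponential tails, so $\EE A=O(L)$. We have
$\ln(\mu_t(q')/\mu_t(q))=\langle q'-q,Y_t-tq\rangle-t|q'-q|^2/2$, and therefore
\begin{equation}\label{eq:ratio}
-A_t(q)-\tfrac34t|q'-q|^2\le\ln\frac{\mu_t(q')}{\mu_t(q)}
\le A_t(q)-\tfrac14t|q'-q|^2 .
\end{equation}
Adding the upper bounds for $(q,q')$ and $(q',q)$ gives
$t|q-q'|^2\le2A_t(q)+2A_t(q')$. Put $\bar A_t=\EE[A\mid\F_t]$ and
$\rho=t|p-m|^2$. Averaging with respect to $\mu_t$, we get
\begin{equation}\label{eq:noise}
\theta\le\bar A_t,\qquad\rho\le2A+2\bar A_t.
\end{equation}
Let $\Lambda=1+100\,\EE A=O(L)$, and let $\zeta$ be the first time at which
$\theta=\Lambda$. By the maximal inequality, $\sup_t\bar A_t<\Lambda$ with
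probability at least $0.99$, and in that case $\zeta=\infty$. Write $[X]$ for the
expected integral of $X\,d\tau$ up to time $\zeta$. By \eqref{eq:isotropy},
$[\gamma^2]$ and $[\theta\gamma^2]$ are $O(L^4)$.

\medskip\noindent{\bf Step 3. The value of $\theta$ is usually near 0 or 1.}
Let $\xi=((\Theta_{11}-\Theta_{22})/2,\,\Theta_{12})$, so that $|\xi|=\gamma$. By
\eqref{eq:filter}, the drift of $\Theta$ is $(\Theta-\Theta^2)\,d\tau$. So the
drifts of $\theta$ and $\xi$ are $(\theta-\theta^2-\gamma^2)\,d\tau$ and
$(1-2\theta)\xi\,d\tau$. The tensor $K$ is symmetric. Write $a,b,c,d$ for
$tK_{111},tK_{112},tK_{122},tK_{222}$. The quadratic variations of $\theta$ and
of $\xi$ (summed over its coordinates) then grow at the rates
\[
\tfrac14(a+c)^2+\tfrac14(b+d)^2
\qquad\text{and}\qquad
\tfrac14(a-c)^2+c^2+\tfrac14(b-d)^2+b^2 .
\]
The first is at most twice the second. Hence the expected quadratic variations
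$V_\theta$ and $V_\xi$ up to time $\zeta$ satisfy $V_\theta\le2V_\xi$.

Apply It\^o's formula to $|\xi|^2$ and to $\theta-\theta^2/2$ up to time
$\min(\zeta,t)$, take expectations, and let $t\to\infty$. These two functions
stay below $\Lambda^2$ and $1/2$, so
\[
V_\xi\le\Lambda^2+4[\theta\gamma^2],\qquad
[\theta(1-\theta)^2]\le\tfrac12+[\gamma^2]+\tfrac12V_\theta .
\]
Thus $V_\theta=O(L^4)$. The operator norm of $\Id-\Theta$ is
$\eta=|1-\theta|+\gamma$. By the last display and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:eta}
[\theta\eta^2]=O(L^4),\qquad[\theta\eta]=O(L^2\sqrt N).
\end{equation}

\noindent{\bf Step 4. There are few changes.}
An \emph{active period} begins when $\theta$ reaches $1/2$, and lasts until
$\theta$ next falls to $1/4$, or until time $\zeta$. Let $\T$ be the set of values
of $\tau$ in active periods. The function $\max(0,\frac12-\theta)^2$ vanishes at
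the beginning of an active period, and equals $1/16$ when $\theta=1/4$. During an
active period its drift is at most $\gamma^2\,d\tau$ plus the increment of the
quadratic variation of $\theta$. So the expected number of active periods is at
most $1+16([\gamma^2]+V_\theta)=O(L^4)$.

\medskip\noindent{\bf Step 5. Counting points.}
Put $G=\ln(M\mu_t(p))$. Substituting $dW=dB+(p-m)\,dt$ in \eqref{eq:filter}
gives $dG=\frac12|p-m|^2dt+\langle p-m,dB\rangle$ and
\begin{multline*}
d\bigl(G+\tfrac12\rho\bigr)
=\Bigl(t\langle p-m,(\Id-\Theta)(p-m)\rangle+\theta^2+\gamma^2\Bigr)d\tau\\
+\langle(\Id-\Theta)(p-m),dB\rangle .
\end{multline*}
We have $\theta\ge1/4$ on $\T$ and $\theta\le1/2$ outside it. So the coefficient
of $d\tau$ differs from the indicator function of $\T$ by at most
$\eta\rho+5\theta\eta$. The quadratic variation of the last term grows by at most
$\eta^2\rho\,d\tau$. Since $\EE[\rho\mid\F_t]=2\theta$, the estimates
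\eqref{eq:eta} and Doob's inequality show that
\[
\EE\sup_{t<\zeta}\Bigl|G+\tfrac12\rho-|\T\cap(-\infty,\tau]|\Bigr|=O(L^2\sqrt N).
\]
By \eqref{eq:noise} and Markov's inequality, with probability at least $1/2$ we
have $\zeta=\infty$, $A=O(L)$, only $O(L^4)$ active periods, and
$G=|\T\cap(-\infty,\tau]|+O(L^2\sqrt N)$ for all $\tau$. At least half of the
points $p$ have a Brownian path for which all this holds. Fix such a path.
Summing \eqref{eq:ratio} over $q'$, with $q=p$, gives
\[
e^{-A-1}\bigl|P\cap D(p,t^{-1/2})\bigr|\le\frac1{\mu_t(p)}
\le e^A\Bigl(\bigl|P\cap D\bigl(p,2\sqrt{(\ln M)/t}\bigr)\bigr|+1\Bigr).
\]
For $t=4^u$ this says that
$f_p(u-O(\log N))-O(L)\le G/\ln2\le f_p(u)+O(L)$. So we can take
$\A_p=\T/(2\ln2)$.
\end{proof}

\section{A Cantor tree on the path}\label{sec:tree}

All squares below are half-open squares of one translate of the dyadic grid.

\begin{definition}
A \emph{Cantor tree} of depth $V$ is a sequence $\Q_0,\dots,\Q_V$ of families of
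squares, where $\Q_0$ is a single square. \emph{Step} $v$ produces $\Q_v$ from
$\Q_{v-1}$ and has one of three types. A \emph{split} replaces every square by
its four quarters. A \emph{shrink} replaces every square by one of its quarters.
A \emph{jump} replaces every square by one smaller subsquare, of any size. We
require that the first $N/4$ steps, and the $N/4$ steps before and after every
jump, are shrinks. A \emph{block} is a maximal run of consecutive splits. The
squares of $\Q_V$ are the \emph{leaves}.
\end{definition}

\begin{proposition}\label{prop:tree}
There are integers $E\approx L^4N^{3/4}$ and $J\approx L^4$, and a Cantor tree of
depth $O(JN)$ with at most $J$ blocks, such that the number $N_1$ of splits
satisfies $|N_1-N|\le E$, and at least a $2^{-E}$ fraction of the leaves contain a
point $\hat p$.
\end{proposition}

\begin{proof}
Put $E_0=L^2\sqrt N$, $\Delta=N^{3/4}$ and $\Gamma=2^{CL}$, and let $\R_p$ be as in
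Step~2. Translate the dyadic grid by a random vector from a very large dyadic
square. By (c), for any given $p$ the following holds with probability at least
$1/2$: for every $r\in\R_p\cup\{2|I_p|\}$, the disc $D(p,r)$ lies in a square of
side at most $\Gamma r$. Fix a translate for which this holds for at least $M/4$
of the points given by Proposition~\ref{prop:profile}, and call these points
\emph{good}. If $p$ is good and $Q$ is the square of side $2^{-u}$ containing it,
then $P\cap D(p,2^{-u-1}/\Gamma)\subseteq Q\subseteq D(p,2^{1-u})$. Therefore
\begin{equation}\label{eq:dyadic}
\log\frac M{|P\cap Q|}=2\,\bigl|\A_p\cap(-\infty,u]\bigr|+O(E_0).
\end{equation}

For $1\le k\le k_0=\lfloor(\log M)/\Delta\rfloor-1$ and good $p$, let $Q^k(p)$ be
the largest square that contains $p$ and at most $M2^{-k\Delta}$ points of $P$.
For fixed $k$ these squares are equal or disjoint. By \eqref{eq:dyadic}, each
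contains at least $M2^{-k\Delta-O(E_0)}$ points of $P$. Hence there are at most
$2^{2\Delta}$ squares $Q^1$, and each $Q^k$ contains at most $2^{2\Delta}$ squares
$Q^{k+1}$.

Let $2^{d_k(p)}$ be the ratio of the sides of $Q^k(p)$ and $Q^{k+1}(p)$. The
corresponding interval of scales $u$ meets $\A_p$ in a set of measure
$\Delta/2+O(E_0)$. So $d_k(p)\le\Delta/2+O(E_0)$, unless this interval has an
endpoint of $\A_p$ in its interior. In that case we call $k$ \emph{exceptional}
for $p$. There are $O(L^4)$ exceptional indices.

We now prune the good points in three stages. First discard those for which
$2\Gamma|I_p|$ exceeds the side of $Q^{k_0}(p)$. This removes $O(\Gamma)$ points
from each square $Q^{k_0}$, which contains at least $2^{\Delta/2}$ points of $P$,
so the loss is negligible. The remaining points have $\hat p\in Q^{k_0}(p)$.
Next, by the pigeonhole principle, make the set of exceptional indices and the
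numbers $\min(d_k(p),N)$ independent of $p$. This costs a factor $N^{O(k_0)}$.
Finally, keep only the most populated square $Q^1$ and, for each exceptional $k$,
only the most populated square $Q^{k+1}$ within each $Q^k$. At least
$M2^{-O(L^4\Delta)}$ points remain. Each $Q^{k_0}$ has at most $2^{2\Delta}$
points, so the remaining points occupy at least $4^N2^{-O(L^4\Delta)}$ of these
squares.

The tree starts with $N/4$ shrinks that lead to $Q^1$. It passes from the squares
$Q^k$ to the squares $Q^{k+1}$ by $d_k$ splits if $k$ is not exceptional. If $k$
is exceptional, it uses $d_k$ shrinks when $d_k<N$, and otherwise $N/4$ shrinks, a
jump, and $N/4$ shrinks. In squares without remaining points the choices are
arbitrary. The number of splits is at most
$k_0(\Delta/2+O(E_0))\le N+O(L^2N^{3/4})$. Comparing the $4^{N_1}$ leaves with the
number of occupied leaves completes the proof.
\end{proof}

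\section{Steep lines}\label{sec:steep}

Fix this tree. Choose one point $\hat p$ in each leaf that contains one, and call
these points and leaves \emph{marked}. Let $a(v)$ be the number of splits after
step $v$, so that a square of $\Q_v$ contains $4^{a(v)}$ leaves. A line meets
$O(2^b)$ cells of a $2^b\times2^b$ grid. Applying this in each block, we get:
\begin{enumerate}
\item[($**$)] Inside a square of $\Q_v$, a line meets at most
$2^{a(v)-a(v')+O(J)}$ squares of $\Q_{v'}$. If there is no jump in $(v,v']$, the
same holds for a strip whose width is the side of these squares.
\end{enumerate}
In particular, a square of $\Q_v$ meets on average at most $2^{a(v)+O(E)}$ of the
$n$ lines.

Given $h>0$, we call a line, edge or segment \emph{steep} if its slope has
absolute value at least $h$.

\begin{lemma}\label{lem:reuse}
Suppose that a convex set $R$ contains $k$ steep segments between marked points,
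with disjoint open $x$-ranges. Then $k\le2(n_R+x_R)$, where $n_R$ is the number of
steep lines that meet $R$, and $x_R$ is the number of pairs of steep lines, with
slopes of the same sign, that cross in $R$.
\end{lemma}

\begin{proof}
A segment of slope at least $h$ between two points of the path meets an edge of
slope at least $h$. Indeed, either the edge at its left end has this property, or
the path goes below the segment and returns to it on such an edge. Negative slopes
are symmetric. An edge cannot meet three of the segments, since it would then
contain both ends of the middle one. So at least $k/2$ steep edges meet $R$.

Suppose that two of these edges are consecutive on a line $\ell$, say of positive
slope. The path leaves $\ell$ and returns to it, so a line of larger slope crosses
$\ell$ in the gap between the two edges. This gap lies in $R$, and different gaps
give different pairs of lines. Hence at most $n_R+x_R$ steep edges meet $R$.
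\end{proof}

An interval $(v,v']$ of steps is \emph{dense} if at least $99\%$ of its steps are
splits. It contains no jump, because there are fewer than $2N$ splits in all and
a jump is flanked by $N/4$ shrinks on each side. A square of $\Q_v$ is \emph{rich}
if at least a $2^{-E-1}$ fraction of its leaves are marked. At least a $2^{-E-1}$
fraction of the squares of $\Q_v$ are rich. Let $C_1$ be a large constant.

\begin{lemma}\label{lem:chords}
Let $(v,v']$ be dense, with length $r\ge C_1E$ and with $b$ splits, and put
$h=2^{r/2}$. Every rich square $Q\in\Q_v$ contains a set of marked points, in
distinct squares of $\Q_{v'}$, such that at least $4^b2^{-E-4}$ of the segments
between $x$-consecutive points of the set are steep.
\end{lemma}

\begin{proof}
Scale $Q$ to have side 1. We can choose $4^b2^{-E-3}\ge2^{1.9r}$ marked points in
squares of $\Q_{v'}$, no two of which touch. At most $2^{3r/2}$ consecutive pairs
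have horizontal distance $2^{-3r/2}$ or more. The other consecutive pairs have
vertical distance at least $2^{-r}$, and so they are steep.
\end{proof}

\begin{lemma}\label{lem:long}
Every dense interval $(v,v']$ has length $O(a(v')+E)$.
\end{lemma}

\begin{proof}
We may assume that Lemma~\ref{lem:chords} applies, and we use its notation. By
Markov's inequality, some rich square $Q\in\Q_v$ meets at most $2^{a(v')+b+O(E)}$
lines. Cut $Q$ into $h$ equal vertical strips, and let $n_i$ steep lines meet the
$i$-th strip. This strip contains $O(2^{3r/2})$ of the chosen points. By
Lemma~\ref{lem:reuse} it contains $O(n_i^2)$ of the steep segments. So it contains
$O(2^{3r/4}n_i)$ of them. Each steep line meets $O(1)$ of the strips, and at most
$h$ segments are not contained in a strip. Therefore
\[
4^b2^{-E-4}\le h+2^{3r/4+a(v')+b+O(E)}.
\]
Since $b\ge0.99r$, the lemma follows.
\end{proof}

The next two lemmas have common hypotheses. We are given a dense interval
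$(v,v']$ of length $r\ge C_1E$ and an integer $S$ with $a(v)\le S\le N/(C_2J)$,
where $C_2$ is a large constant. We choose $v_0$ with $a(v_0)=5S$. Note that
$S\ge0.99r$.

\begin{lemma}\label{lem:crossings}
At least a $2^{-O(E)}$ fraction of the squares of $\Q_{v_0}$ contain a crossing of
two lines at an angle of at most $2^{-r/2}$.
\end{lemma}

\begin{proof}
Put $h=2^{r/2}\le2^S$. By averaging, at least a $2^{-E-3}$ fraction of the squares
$Q'\in\Q_{v_0}$ contain at least $2^{8S-E-2}$ rich squares of $\Q_v$ and meet at
most $2^{5S+O(E)}$ lines. Fix such a square $Q'$. Sort its marked points by
$x$-coordinate, and break this sequence into \emph{runs} at the steep consecutive
pairs. No two points of one run form a steep segment.

Each rich square $Q$ contains steep segments $p_1p_2$ and $p_3p_4$ with
$x(p_1)<x(p_2)\le x(p_3)<x(p_4)$, by Lemma~\ref{lem:chords}. Assign to $Q$ the run
containing $p_2$. This run contains neither $p_1$ nor $p_4$, so its width $w$ is
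less than the side of $Q$. A run of width $w$ lies in a $w\times hw$ box, and such
a box meets only $O(h)$ disjoint squares of side greater than $w$. So each run is
assigned to $O(h)$ squares, and there are at least $2^{7S-O(E)}$ runs.

If $C_1$ is large, this is far more than the number of lines meeting $Q'$. By
Lemma~\ref{lem:reuse}, two steep lines with slopes of the same sign cross in $Q'$.
Their angle is at most $1/h$.
\end{proof}

\begin{lemma}\label{lem:variation}
There is an integer $s$ with $r/3\le s=O(S)$ and the following property. Let $w_i$
be the number of splits in the \emph{window} $((i-1)s,is]$. Then $w_1=0$ and
\[
\sum_{i\ge1,\ (i+1)s\le v_0}\max(0,w_{i+1}-w_i)=O(S).
\]
\end{lemma}

\begin{proof}
Take one crossing, with its two lines, from each square given by
Lemma~\ref{lem:crossings}. We shall twice pass to a subset of these crossings, of
size at least $4^{N_1}2^{-O(S)}$. For such a subset let $z$ be a uniformly random
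member, let $\ell,\ell'$ be its lines, and let $Q_u$ be the square of $\Q_u$ that
contains it. Entropies are now taken to base 2. For a function $X$ of $z$ put
\[
\Phi(X)=H(\ell\mid X)+H(\ell'\mid X)-H(z\mid X).
\]
This is the mutual information of $\ell$ and $\ell'$ given $X$, so
$\Phi(X)\ge0$. For constant $X$ it is $O(S)$. If $X'$ determines $X$, the chain
rule gives
\begin{equation}\label{eq:chain}
\Phi(X')=\Phi(X)+H(X'\mid\ell,X)+H(X'\mid\ell',X)-H(X'\mid X).
\end{equation}
The \emph{deficit} $\delta(u,u')=2(a(u)-a(u'))-H(Q_{u'}\mid Q_u)$ is nonnegative
and additive over consecutive intervals, and $\delta(0,v_0)=O(S)$.

We first show that the angles are not too small. Suppose that half of the
crossings have angle at most $2^{-s_0}$, where $s_0\le N/(4J)$, and use these
crossings. There are at least $N/2$ splits up to step $v_0$, in at most $J$
blocks. So some interval $(u,u+s_0]$ up to $v_0$ consists of splits. By
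\eqref{eq:chain} and ($**$), $\Phi(Q_u)=O(S)$. Round the direction of $\ell$ to a
multiple of $2^{-s_0}$, and cut $Q_u$ into strips in the rounded direction, of
width $2^{-s_0}$ times its side. Let $X'$ consist of $Q_u$, this direction, and
the strip containing $z$. Given $Q_u$, either of the two lines leaves only $O(1)$
possibilities for $X'$. Also
\[
H(X'\mid Q_u)\ge H(Q_{u+s_0}\mid Q_u)-H(Q_{u+s_0}\mid X')\ge s_0-O(S).
\]
Hence $0\le\Phi(X')\le O(S)-s_0$, that is, $s_0=O(S)$. As $C_2$ is large, we
conclude that half of the crossings have angle at least $2^{-O(S)}$.

By the pigeonhole principle we can now pass to a subset in which all angles lie
in $(2^{-s-1},2^{-s}]$, and the directions of $\ell$ and $\ell'$ lie in two fixed
arcs of length $2^{-s-3}$. Here $r/3\le s=O(S)$ and $s\le N/8$; in particular
$w_1=0$. All the lines are within angle $O(2^{-s})$ of one direction $e$, and any
line from the first arc makes an angle of at least $2^{-s-2}$ with any line from
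the second.

Fix a nested dyadic system of strips parallel to $e$. Let $\Pi_i$ be the strip
that contains $z$ and whose width is the side of $Q_{is}$. Put
\[
X_i=(Q_{(i-1)s},\Pi_i),\qquad X_i'=(Q_{is},\Pi_i).
\]
Then $X_{i+1}$ determines $X_i'$, which determines $X_i$. As $X_1$ has $O(1)$
values, $\Phi(X_1)=O(S)$. We claim that, with $\delta_i=\delta(is,(i+1)s)$,
\begin{equation}\label{eq:step}
\Phi(X_{i+1})\le\Phi(X_i)-\max(0,w_{i+1}-w_i)+\delta_i+O(J).
\end{equation}
If $w_i=w_{i+1}=0$, then $H(X_{i+1}\mid X_i)=O(1)$, and \eqref{eq:step} follows
from \eqref{eq:chain}. Otherwise the two windows contain no jump, and we
distinguish two cases.

\noindent{\bf Case 1.} $w_{i+1}>w_i$. By \eqref{eq:chain} and ($**$),
\[
\Phi(X_i')\le\Phi(X_i)+H(X_i'\mid X_i)\le\Phi(X_i)+w_i+O(J).
\]
Given $Q_{is}$, either line leaves $O(1)$ possibilities for $\Pi_{i+1}$. So
$\Phi(X_{i+1})\le\Phi(X_i')-H(X_{i+1}\mid X_i')+O(1)$. Since $Q_{is}$ leaves
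$O(1)$ possibilities for $X_i'$, another use of ($**$) gives
\begin{align*}
H(X_{i+1}\mid X_i')
&\ge H(Q_{(i+1)s}\mid Q_{is})-H(Q_{(i+1)s}\mid X_{i+1})-O(1)\\
&\ge(2w_{i+1}-\delta_i)-w_{i+1}-O(J).
\end{align*}
These three inequalities give \eqref{eq:step}.

\noindent{\bf Case 2.} $w_{i+1}\le w_i$. Resample $\ell'$, conditionally on
$X_{i+1}$ and independently of $\ell$, to obtain $\ell''$. Both $\ell$ and
$\ell''$ meet $Q_{is}\cap\Pi_{i+1}$. By the bounds on their directions, they cross
at a distance from $Q_{is}$ that is at most a constant times its side. So $\ell$,
$\ell''$ and $X_i$ leave only $O(1)$ possibilities for $X_{i+1}$. Computing
$H(\ell,\ell'',X_{i+1}\mid X_i)$ in two ways, we find
\[
H(X_{i+1}\mid X_i)+H(\ell\mid X_{i+1})+H(\ell'\mid X_{i+1})
\le H(\ell\mid X_i)+H(\ell'\mid X_i)+O(1).
\]
This says that $\Phi(X_{i+1})\le\Phi(X_i)+O(1)$, and again \eqref{eq:step} holds.

Now sum \eqref{eq:step} over $i$ and use $\Phi\ge0$. The deficits add up to
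$O(S)$. There are $O(JN/s)$ windows, so the other errors add up to $O(J^2N/s)$.
This is also $O(S)$, because $s,S\ge N^{3/4}$ and $J^2\le N^{1/2}$.
\end{proof}

\section{Proof of Theorem \ref{thm:path}}\label{sec:proof}

Let $\A$ be the set of splits. We say that $\A$ is \emph{$(E',J')$-simple} if it
differs in at most $E'$ steps from a union of at most $J'$ intervals of steps. The
next lemma reduces the number of intervals, at a polynomial cost in the error.

\begin{lemma}\label{lem:simplify}
There is a constant $C_3$ with the following property. Suppose that $\A$ is
$(E',J')$-simple, where $J'\ge1$ and $C_3EJ'\le E'\le N/(C_3J)$. Then $\A$ is
$(\rho^{C_3}E',J'/\rho)$-simple for some $\rho$ with $2\le\rho\le J'$.
\end{lemma}

\begin{proof}
Let $\B$ be the approximating union of intervals. It has at most $2J'$
\emph{boundaries}, by which we mean places between a step in $\B$ and an adjacent
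step outside it. For $S_1<S_2$, the \emph{stage} $[S_1,S_2]$ is the interval of
steps $(v,v']$, where $v$ and $v'$ are the last indices with $a(v)=S_2$ and
$a(v')=S_1$. It contains $S_2-S_1$ splits. We choose a large constant $k$ below,
and then take $C_3$ large in terms of $k$.

\noindent{\bf Case 1.} $J'\le k$. One of the stages $[C^iE',C^{i+1}E']$,
$0\le i\le2k$, has no boundary in its interior. It contains more than $E'$ splits,
so it lies in $\B$, and it is dense if $C$ is large. Its length is at least
$(C-1)C^iE'$. For large $C$ this contradicts Lemma~\ref{lem:long}, so this case
does not occur.

\noindent{\bf Case 2.} $J'>k$. Among the $k$ stages $[S/2,S]$ with $S=2^iE'$ and
$10\le i<10+k$, there is one with at most $2J'/k$ boundaries in its interior. It
meets $\B$ in at most $2J'/k$ intervals, of total length at least $S/2-E'$. Those
that are not dense have total length at most $100E'$. So one of the intervals is
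dense and has length
\[
r\ge\frac{kS}{8J'}\ge C_1E.
\]
Apply Lemma~\ref{lem:variation} to it, and put $\sigma=J's/S\ge k/24$.

Consider the windows that end at or before step $v_0$. For a threshold $\vartheta$,
count the indices $i$ with $w_i\le\vartheta<w_{i+1}$. The integral of this count
over $\vartheta$ is the sum in Lemma~\ref{lem:variation}. So for some
$\vartheta\in[s/3,2s/3]$ the union $\B'$ of the windows with $w_i>\vartheta$
consists of at most $C_4S/s$ intervals. Here $C_4$ is a constant that does not
depend on $k$, and we may assume that $C_4\ge1$ and $s\le C_4S$.

In a window with no boundary of $\B$ in its interior, $\B'$ differs from $\A$ in at
most twice as many steps as $\B$ does. At most $2J'$ windows have a boundary in
their interior, and at most $5S+s$ splits come after the last window. So $\B'$
differs from $\A$ in at most
\[
2E'+2J's+5S+s\le10\sigma S
\]
steps, provided that $\sigma\ge1$. Take $k\ge48C_4$ and $\rho=\sigma/C_4\ge2$. Then
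$\B'$ has at most $C_4S/s=J'/\rho$ intervals, and $J'/\rho\ge1$. Its error is at
most $10C_42^{10+k}\rho E'\le\rho^{C_3}E'$.
\end{proof}

The set $\A$ is a union of at most $J$ blocks, so it is $(C_3EJ,J)$-simple. Apply
Lemma~\ref{lem:simplify} as long as possible. The condition $C_3EJ'\le E'$ is
preserved, and the product $E'(J')^{C_3}$ does not change. The number $J'$ is at
least halved each time and stays at least 1, so the process stops. It can stop only
because $E'>N/(C_3J)$. Hence
\[
\frac N{C_3J}<E'\le C_3EJ^{C_3+1}.
\]
Since $E=O(L^4N^{3/4})$ and $J=O(L^4)$, this gives
$N^{1/4}=O(L^{4C_3+12})$. But $L=N^\alpha$, and $C_3$ does not depend on $\alpha$.
For $\alpha<1/(16C_3+48)$ and large $n$ this is a contradiction. So
$\lambda(n)<n^22^{-(\log n)^\alpha}$, which proves Theorem~\ref{thm:path}.\qed

\medskip
Theorem~\ref{thm:antichain} follows, with a slightly smaller $c$, from
$\lambda(n)/2\le g(n)\le2\lambda(n)+4$ and the lower bound of \cite{BRSSS04}. In
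terms of Problem~\ref{problem}, we have shown that
$\log(n^2/\lambda(n))=(\log n)^{\Theta(1)}$. We do not know whether the exponent
$1/2$ of the construction is the true one.

\end{document}
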